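# Secant varieties of Veronese varieties: failure of Cohen–Macaulayness, equations of exponential degree, and NP-hardness of border rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kanev asked for the equations of the secant varieties of Veronese varieties, and whether these varieties are projectively normal and arithmetically Cohen–Macaulay. Geramita conjectured that they are always arithmetically Cohen–Macaulay. We show that, for every degree $d\ge3$ and in enough variables, the $r$-th secant variety is neither normal nor Cohen–Macaulay when $r\ge52$. We also show that it cannot be cut out, even as a set, by equations of degree $2^{o(r)}$, and that membership in it is NP-hard. The same construction shows that computing the border rank of a tensor and deciding smoothability of a finite algebra are NP-hard.

## 1. Introduction

We work over $\mathbb C$. For a projective variety $Y$, let $\sigma_r(Y)$ be the closure of the union of the spans of $r$ points of $Y$. Put
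$$\Sigma(r,d,n)=\sigma_r(v_d(\mathbb P^n)),\qquad \Theta_r=\sigma_r(\mathbb P^{r-1}\times\mathbb P^{r-1}\times\mathbb P^{r-1}).$$
These parametrize forms of border Waring rank at most $r$ and $r\times r\times r$ tensors of border rank at most $r$.

Kanev [Ka] proved that $\Sigma(2,d,n)$ is projectively normal and arithmetically Cohen–Macaulay (ACM), with ideal generated by catalecticant minors. He asked for the generators of the ideal of $\Sigma(r,d,n)$, and whether the two properties hold in general. Geramita conjectured that every $\Sigma(r,d,n)$ is ACM ([Ge]; see [Oe, §2]).

### Previous results

*Singularities.* Both properties hold classically for $d=2$ and for $n=1$. Choi, Lacini, Park and Sheridan [CLPS] proved them for $d\gg0$ when $n\le2$ or $r\le3$. They related the general case to the Gorenstein locus of the smoothable component of the Hilbert scheme. They noted that no non-normal point of that component was known, Gorenstein or not.

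Lee [Le] found a non-Cohen–Macaulay point of the smoothable component, at a non-Gorenstein algebra. The pathologies of Jelisiejew [Je2] and Oszer [Os] concern the full Hilbert scheme. Those of Ercan [Er] concern the isospectral cover.

*Equations.* For $d\ge2r$, the middle catalecticant minors cut out the cactus variety, which is in general larger than $\Sigma(r,d,n)$ [BB]. They generate the ideal of $\Sigma(r,d,n)$ for $n\le2$ and $d\gg0$ [AP]. For determinantal equations separating secant from cactus varieties, see [DM].

Sam [Sa] proved that the ideal is generated in degrees bounded by a function $C(r)$. Eisenbud's question [BGL, Question 1.5] asks in particular whether degree $r+1$ suffices for sufficiently positive embeddings. I know of no earlier superpolynomial lower bound for $C(r)$.

*Complexity.* Tensor rank [Hå], Waring rank [Sh] and border completion rank [BIJL] are NP-hard. As far as I know, the question was open for border rank and for border Waring rank.

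### New results

**Theorem A.** *Let $r\ge52$. The following varieties fail Serre's condition $S_2$, so they are neither normal nor Cohen–Macaulay:*

1. *$\Sigma(r,d,n)$, for all $d\ge3$ and $n\ge r-1$;*
2. *$\sigma_r(Y)$, for every smooth projective $Y$ of dimension at least $25$ embedded by a complete $(2r-1)$-very ample linear system, and in particular $\Sigma(r,d,n)$ for $n\ge25$ and $d\ge2r-1$;*
3. *$\Theta_r$;*
4. *the Gorenstein locus of the smoothable component of $\operatorname{Hilb}_r(\mathbb A^n)$, for $n\ge25$.*

This answers Kanev's question on normality and Cohen–Macaulayness negatively and disproves Geramita's conjecture, in every degree $d\ge3$.

**Theorem B.** *Suppose $k=\lfloor r/(4\cdot10^9)\rfloor\ge4$, $d\ge3$ and $n\ge r-1$. Each of $\Sigma(r,d,n)$ and $\Theta_r$ meets some line, not contained in it, in at least $2^{k-1}$ points. Hence neither is cut out set-theoretically by equations of degree less than $2^{k-1}$.*

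Thus Sam's function $C(r)$ grows at least exponentially, and raising $d$ does not help.

**Theorem C.** *The following problems, with rational input, are NP-hard:*

1. *deciding whether an $r\times r\times r$ tensor has border rank at most $r$;*
2. *for fixed $d\ge3$, deciding whether a form of degree $d$ in $r$ variables has border Waring rank at most $r$;*
3. *deciding whether a finite Gorenstein algebra, given by its multiplication table, is smoothable.*

Theorems B and C come from one construction.

**Theorem D.** *For $k\ge4$ and $a\in(\mathbb C^*)^k$ there is an explicit graded Gorenstein algebra $B_a$, of dimension $r(k)<4\cdot10^9k$, which is smoothable if and only if*
$$\pm a_1\pm\dots\pm a_k=0$$
*for some choice of signs. Its structure constants are affine-linear functions of $1/a_1,\dots,1/a_k$, with rational coefficients computable in time polynomial in $k$.*

The main difficulty with border rank is controlling limits. We do this through deformations of negative weight, an idea going back to Iarrobino–Emsalem [IE] and developed by Jelisiejew [Je1] and Szachniewicz [Sz]. We build algebras for which these deformations can be determined by hand. No computer calculation is used, and the constants are not optimized.

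## 2. Algebras and secant varieties

Algebras are commutative, associative and unital. A functional $\varphi$ on a finite-dimensional algebra $A$ is *nondegenerate* if the form $\varphi(bb')$ is. Such a functional exists exactly when $A$ is Gorenstein.

Fix a nonzero vector $1\in\mathbb C^r$. Let $\mathcal A_r$ be the closure of the set of products on $\mathbb C^r$ with unit $1$ that define reduced algebras. It is an irreducible variety, and its points are the smoothable algebras.

We use two standard facts; see [Po, BJ].

- The algebra $A\times\mathbb C$ is smoothable if and only if $A$ is, and $\mathcal A_{r+1}$ at $A\times\mathbb C$ is smoothly equivalent to $\mathcal A_r$ at $A$.
- For smooth $Y$, the smoothable component of $\operatorname{Hilb}_r(Y)$ at $\operatorname{Spec}A\subset Y$ is smoothly equivalent to $\mathcal A_r$ at $A$.

Condition $S_2$ is invariant under smooth equivalence. The following dictionary is essentially due to Bläser and Lysikov [BL].

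**Lemma 1.** *Let $\dim A=r$ and $d\ge3$.*

*(a) For nondegenerate $\varphi$, the form $b\mapsto\varphi(b^d)$ lies in the cone over $\Sigma(r,d,r-1)$ if and only if $A$ is smoothable.*

*(b) The multiplication tensor of $A$ lies in the cone over $\Theta_r$ if and only if $A$ is smoothable.*

*When $A$ is smoothable, each cone at the given point is smoothly equivalent to $\mathcal A_r$ at $A$.*

*Proof.* (a) Regard a form $f$ as a symmetric multilinear function. On the open set where $\beta(b,b')=f(1^{d-2},b,b')$ is nondegenerate, define a product and a functional by
$$\beta(bb',b'')=f(1^{d-3},b,b',b''),\qquad \varphi(b)=f(1^{d-1},b).$$
This morphism is a left inverse of $(A,\varphi)\mapsto\varphi(b^d)$.

A reduced algebra gives a sum of $r$ powers. Conversely, a general sum $\sum\ell_i^d$ comes from the reduced algebra with characters $\ell_i/\ell_i(1)$. Taking closures identifies the part of the cone in our open set with the variety of pairs $(A,\varphi)$, where $A\in\mathcal A_r$ and $\varphi$ is nondegenerate.

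(b) Consider bilinear maps $T$ for which $L=T(\cdot,1)$ and $L'=T(1,\cdot)$ are invertible. Such a map is equivalent to the pair $(L,L')$, subject to $L1=L'1$, together with the product $L^{-1}T(b,L'^{-1}Lb')$, which has unit $1$. A general tensor of rank $r$ gives a reduced algebra, and a reduced algebra gives a tensor of rank $r$. Take closures again. ∎

A *symmetric module* over a finite-dimensional algebra $R$ is a finite-dimensional module $M$ with a nondegenerate symmetric form such that $\langle xm,m'\rangle=\langle m,xm'\rangle$. Define an algebra
$$D(R,M)=R\oplus M\oplus R^*$$
as follows. The subalgebra $R$ acts naturally on $M$ and $R^*$. The product $mm'\in R^*$ is the functional $x\mapsto\langle xm,m'\rangle$, and $R^*\cdot(M\oplus R^*)=0$.

The functional $\varphi(x+m+f)=f(1)$ is nondegenerate, and
$$\varphi\big((x+m+f)^d\big)=d\,f(x^{d-1})+\tbinom d2\langle x^{d-2}m,m\rangle.\tag{1}$$

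**Lemma 2.** *If $R$ is reduced, then $D(R,M)$ is smoothable.*

*Proof.* It is a product of algebras $D(\mathbb C,\mathbb C^j)$. Choose a nondegenerate functional $\varphi$ on $\mathbb C^{j+2}$ with $\varphi(1)=0$. The filtration $\mathbb C1\subset\ker\varphi\subset\mathbb C^{j+2}$ has associated graded algebra $D(\mathbb C,\mathbb C^j)$. ∎

## 3. A module that imposes one linear equation

Let $J$ be a finite set with $|J|\ge4$. For $\lambda\in\mathbb C^J$ put
$$\Gamma_\lambda=\mathbb C[e_j:j\in J]/(e_ie_j-\delta_{ij}\lambda_je_j).$$
This algebra has basis $1,e_j$, and it is reduced when all $\lambda_j\ne0$. We grade $\Gamma_0$ by $\deg e_j=1$.

Fix $c\in(\mathbb C^*)^J$. On the space with basis $y_j,z_j$ $(j\in J)$, set
$$e_iy_j=\delta_{ij}z_j,\quad e_iz_j=\delta_{ij}\lambda_jz_j,\quad \langle y_j,z_j\rangle=1/c_j,\quad\langle z_j,z_j\rangle=\lambda_j/c_j,$$
with all other pairings zero. This is a symmetric $\Gamma_\lambda$-module. The vector $\zeta=\sum c_j(z_j-\lambda_jy_j)$ is killed by every $e_j$, and
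$$\langle\zeta,y_j\rangle=1,\qquad\langle\zeta,z_j\rangle=0,\qquad\langle\zeta,\zeta\rangle=-c\cdot\lambda .$$
Hence, over the hyperplane $c\cdot\lambda=0$, we obtain a flat family of symmetric modules
$$P_c(\lambda)=\zeta^\perp/\mathbb C\zeta .$$
Each contains $N=\{\sum p_jy_j:\sum p_j=0\}$, and for $p,q\in N$,
$$\langle p,q\rangle=0,\qquad\langle e_jp,q\rangle=p_jq_j/c_j.\tag{2}$$

The module $P_c=P_c(0)$ is $N\oplus N^*$, in degrees $0$ and $1$, with action given by (2). The space $N^*$ is spanned by the $z_j$, subject only to $\sum c_jz_j=0$, and $e_jp=p_jz_j$.

In the next lemma, every module is graded so that it is generated in degree $0$. Its relations then have degree $1$.

**Lemma 3.** *The following hold over $\Gamma_0$.*

*(a) $\operatorname{End}(P_c)_0=\mathbb C$, and $\operatorname{Hom}(P_c,P_{c'})_0=0$ if $c,c'$ are not proportional.*

*(b) $\operatorname{Ext}^1(P_c,P_c)$ vanishes in negative degrees.*

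*(c) If $|J|=4$, all degree-zero maps $P_c\to\Gamma_0$, $\Gamma_0^*\to\Gamma_0$ and $\Gamma_0^*\to P_c$ vanish.*

*(d) Let $|J|=4$. Let each of $Y,Y'$ be $\Gamma_0^*$ or some $P_c$, and let $W$ be $\Gamma_0$ or some $P_c$. Then $\operatorname{Hom}(Y\otimes_{\Gamma_0} Y',W)_0=0$.*

*Proof.* (a) A homomorphism $f$ satisfies $p_jf(z_j)=f(p)_jz'_j$, so $f(p)_j=\gamma_jp_j$ for scalars $\gamma_j$. Since $f(N)\subset N$, all $\gamma_j$ equal one scalar $\gamma$. Then $\gamma\sum c_jz'_j=0$, which proves the claim.

(b) Only degree $-1$ can occur. Write $m_j$ for the action of $e_j$. An extension of degree $-1$ is given by degree-zero operators $E_j$ with $m_iE_j+E_im_j=0$.

Define $g:N^*\to N$ by $g(\sum m_jp^j)=\sum E_jp^j$ for $p^j\in N$. This is well defined: if $\sum m_jp^j=0$, then $\sum E_jp^j$ is killed by every $m_i$, so it is zero. Now $E_j=[g,m_j]$, and the extension splits.

(c) A nonzero degree-zero map to $\Gamma_0$ would be surjective. But the degree-one parts of $P_c,\Gamma_0^*,\Gamma_0$ have dimensions $3,1,4$. The last case is dual to the first.

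(d) A nonzero map $\psi$ gives nonzero degree-zero maps $Y\to W$ and $Y'\to W$. By (a) and (c), we may assume $Y=Y'=W=P_c$. By (a), $\psi(p,q)=f(p)q=g(q)p$ on $N\times N$, for functionals $f,g$. As $\dim N>1$, this forces $\psi=0$. ∎

Now let $X$ have basis $e_i$ indexed by a finite set $I\supseteq J$, where $e_i$ acts as zero on $P_c$ for $i\notin J$. A *syzygy* is an element of $\ker(X\otimes N\to N^*)$.

**Lemma 4.** *Suppose $\alpha:S^2X\to X$ satisfies*
$$\sum_{i,j}\langle\alpha(e_ie_j)p^i,q^j\rangle=0\tag{3}$$
*for all syzygies $\sum e_i\otimes p^i$ and $\sum e_j\otimes q^j$. Then there are unique $\tau\in\mathbb C^I$ and $\lambda\in\mathbb C^J$ with*
$$\alpha(e_ie_j)\equiv\tau_ie_j+\tau_je_i+\delta_{ij}\lambda_je_j\pmod{\operatorname{span}(e_l:l\notin J)}.$$
*Moreover, $c\cdot\lambda=0$.*

*Proof.* Write $\alpha(e_ie_j)=\sum_l\alpha_{ij}^le_l$. Given $l\in J\setminus\{i,j\}$, choose distinct $l'\in J\setminus\{l,i\}$ and $l''\in J\setminus\{l,j\}$. Applying (3) to the syzygies $e_i\otimes(y_l-y_{l'})$ and $e_j\otimes(y_l-y_{l''})$ gives $\alpha_{ij}^l=0$.

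For $i\in J$, choose $p^i\in N$ with $i$-th coordinate $c_i$. Then $\eta=\sum_{i\in J}e_i\otimes p^i$ is a syzygy. Pairing it with any syzygy of the form $e_j\otimes q$ gives $\sum_{i\in J\setminus\{j\}}\alpha_{ij}^iq_i=0$. Hence $\alpha_{ij}^i=\tau_j$ is independent of $i\in J\setminus\{j\}$. This gives the stated form, and uniqueness is clear.

The term $\tau_ie_j+\tau_je_i$ contributes zero to (3). Pairing $\eta$ with itself therefore gives $\sum c_j\lambda_j=0$. ∎

We will use the vectors
$$c(\ell)=(1,\ell,\ell^2,-1-\ell-\ell^2),\qquad\ell=1,2,\dots$$
Any three of them span the hyperplane orthogonal to $(1,1,1,1)$.

## 4. Proofs of Theorems B, C and D

### 4.1. The construction

Let $R$ be the tensor product of thirteen algebras $\Gamma_0$, indexed by $s=0,\dots,12$. Factor $0$ has $k$ variables, and each other factor has four. Write $e_{s,j}$ for the variables. The *links* are the pairs
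$$(e_{0,i},e_{1,1})\quad(1\le i\le k),\qquad(e_{s,1},e_{s+1,1})\quad(1\le s\le11).$$
Number them $\ell=1,\dots,k+11$.

For a link $(e,e')$, make $Q=\mathbb C[\xi]/(\xi^2)$ a module over the two factors it touches: $e$ and $e'$ act as $\xi$, and the other variables act as zero. The form on $Q$ is the coefficient of $\xi$ in a product.

Let $M_\ell$ be the tensor product of this $Q$ with one module for each of the eleven untouched factors. Use $P_a$ for factor $0$, if it is untouched, and $P_{c(\ell)}$ for the others. Set
$$M=\bigoplus_\ell M_\ell,\qquad B=B_a=D(R,M).$$
This algebra is graded, with $R$ in degrees $0,\dots,13$, $M$ in degrees $2,\dots,14$, and $R^*$ in degrees $3,\dots,16$. Its dimension is
$$r(k)=2(k+1)5^{12}+2k\,6^{11}+44(k-1)6^{10}<4\cdot10^9k .$$

A nonzero monomial of $R$ contains at most one variable of factor $0$. So, by (2), the structure constants of $B_a$ and the forms (1) are affine-linear in the $1/a_i$. Their coefficients are rational and computable in polynomial time.

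### 4.2. A vanishing signed sum gives a smoothing

Suppose $\sum\epsilon_ia_i=0$ with $\epsilon_i=\pm1$. For $\theta\in\mathbb C$, replace factor $0$ by $\Gamma_{\theta\epsilon}$ and each other factor by $\Gamma_{(\theta,\theta,\theta,\theta)}$. Every $P_c$ that occurs deforms to $P_c(\lambda)$.

For a link, we now have $e^2=\lambda e$ and $e'^2=\lambda'e'$ with $\lambda'=\pm\lambda$. Deform $Q$ to $\mathbb C[\xi]/(\xi^2-\lambda\xi)$. Let $e$ act as $\xi$, and let $e'$ act as $\xi$ or $\xi-\lambda$ according to the sign.

Applying $D$ gives a flat family with fibre $B_a$ at $\theta=0$. Its other fibres are smoothable by Lemma 2. Hence $B_a$ is smoothable.

### 4.3. A necessary condition for smoothability

Let $B\ne\mathbb C$ be any finite-dimensional, nonnegatively graded algebra with $B_0=\mathbb C$. A *lift* of $B$ is an algebra structure
$$*=\mu_0+\mu_1+\mu_2+\cdots$$
on the same space, with the same unit, where $\mu_0$ is the product of $B$ and $\mu_j$ lowers degree by $j$.

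The first nonzero $\mu_l$ with $l>0$ is the *leading term*. It is a symmetric Hochschild cocycle. The coboundaries are the maps $\delta h(b,b')=bh(b')+h(b)b'-h(bb')$.

**Lemma 5.** *If $B$ is smoothable, it has a lift whose leading term is not a coboundary.*

*Proof.* Choose a product $\mu(t)$ over $\mathbb C[[t]]$, with unit $1$, special fibre $B$, and nonzero discriminant $\Delta$. Decompose $\mu(t)=\sum_{j\in\mathbb Z}\mu_j(t)$, where $\mu_j(t)$ lowers degree by $j$.

Give $\mu_j$ weight $j$. In a homogeneous basis $(b_i)$, the discriminant is homogeneous of weight $w=2\sum\deg b_i>0$. Hence
$$s=\min_{j>0}\frac{\operatorname{ord}_t\mu_j}{j}$$
is finite and positive. Since $\operatorname{ord}_t\mu_j\ge js$ for every integer $j$, we have $ws\le\operatorname{ord}_t\Delta$. Let $l$ be the least positive $j$ attaining the minimum.

Changes of basis that fix $1$ and are the identity modulo $t$ preserve $\operatorname{ord}_t\Delta$. The index $l$ and the denominator of $s$ are bounded. So we can choose such a basis maximizing $(s,l)$ lexicographically.

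The product $\sum t^{-js}\mu_j(t)$ is obtained from $\mu(t)$ by rescaling along the grading. Its limit at $t=0$ is a lift with leading term of degree $-l$.

Suppose this term is $\delta h$, with $h$ of degree $-l$. The number $ls$ is a positive integer, so we may change basis by $1+t^{ls}h$. On the rescaled product this is the constant change of basis $1+h$. It preserves the inequalities $\operatorname{ord}_t\mu_j\ge js$, and the new limit has no terms of degrees $-1,\dots,-l$. Thus $(s,l)$ increases, a contradiction. ∎

### 4.4. Negative deformations are detected on $R$

Return to $B=B_a$, and put $B'=M\oplus R^*$.

**Lemma 6.** *The spaces $\operatorname{Hom}_R(B,B)$, $\operatorname{Ext}^1_R(B,B)$ and $\operatorname{Hom}_R(B'\otimes_RB',B)$ vanish in negative degrees.*

*Proof.* The summands $R,M_\ell,R^*$ are generated in degrees $0,2,3$. The *normalized degree* of a map or extension is its degree after shifting each summand to be generated in degree $0$.

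Each summand is a tensor product of modules with linear relations. So, over any group of factors, Hom has normalized degrees at least $0$, and $\operatorname{Ext}^1$ has normalized degrees at least $-1$. We apply the Künneth formula to each pair of summands $(Y,W)$.

*Case $Y=R$ or $W=R^*$.* Here $\operatorname{Ext}^1(Y,W)=0$. The space $\operatorname{Hom}(R,B)=B$ lies in nonnegative degrees. By self-duality of $B$, so does $\operatorname{Hom}(B,R^*)$.

*Case $Y=W=M_\ell$.* By Lemma 3(b), it suffices to show $\operatorname{Ext}^1(Q,Q)_{-1}=0$. Such a class is represented by a homomorphism $h:\operatorname{Ann}Q\to Q$ sending linear forms to scalars. If $y\ne e$ is a variable in the factor of $e$, then $ey=0$ gives $h(y)=0$. The same holds in the factor of $e'$. Finally, $(e+e')(e-e')=0$ gives $h(e-e')=0$.

*All other pairs.* At least eight of the factors $1,\dots,12$ are untouched by the links involved. On each of them, Hom has degrees at least $1$, by Lemma 3(a),(c). Hence $\operatorname{Hom}(Y,W)$ and $\operatorname{Ext}^1(Y,W)$ have normalized degrees at least $6$. Undoing the shifts lowers this by at most $3$.

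It remains to treat maps $Y\otimes_RY'\to W$ with $Y,Y'\subset B'$. If $W=R^*$, adjunction and self-duality identify these with elements of $\operatorname{Hom}_R(B,B)$ of the same degree.

Otherwise, at least six of the factors $1,\dots,12$ are untouched by the at most three links involved. By Lemma 3(d), the normalized degree is at least $6$. Undoing the shifts lowers it by at most $6$. ∎

**Corollary 7.** *Let $\psi$ be a homogeneous symmetric cocycle on $B$ of negative degree. If $\psi|_{R\times R}$ is the coboundary of a map $R\to B$, then $\psi$ is a coboundary.*

*Proof.* After subtracting a coboundary, $\psi(R,R)=0$. Then $\psi|_{R\times B}$ defines a self-extension of the $R$-module $B$. By Lemma 6, $\psi(x,b)=xh(b)-h(xb)$ for some $h$ of negative degree. The restriction $h|_R$ is $R$-linear, hence zero.

So, after subtracting $\delta h$, we have $\psi(R,B)=0$. The cocycle identity now says that $\psi$ is $R$-bilinear on $B'\times B'$. It vanishes by Lemma 6. ∎

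### 4.5. A smoothing gives a vanishing signed sum

Suppose $B_a$ is smoothable, and take a lift $*$ as in Lemma 5.

**Step 1: the linear equations.** Fix a factor $s$, with variables $e_j$ spanning $X_s$. Since $e_ie_j=0$ in $B$,
$$e_i*e_j=\alpha(e_ie_j)+\text{scalar},\qquad\alpha(e_ie_j)\in B_1=R_1 .$$
Associativity gives $\alpha(e_ie_j)e_l=\alpha(e_ie_l)e_j$ in $R_2$. Taking $l\ne j$ shows that $\alpha(e_ie_j)\in X_s$.

Write $*$-multiplication by $e_j$ as $m_j+E_j+\cdots$, in degrees $1,0,\dots$. Then $m_iE_j+E_im_j$ is multiplication by $\alpha(e_ie_j)$ in $B$.

Every $P_c$ used in factor $s$ is a direct summand of $B$ over that factor. Compress the last identity to this summand and pair it with two syzygies. Both terms on the left give zero, so (3) holds.

By Lemma 4, there are translates $\tilde e_j=e_j-\tau_j$ with
$$\tilde e_i*\tilde e_j=\delta_{ij}\lambda_j\tilde e_j+\kappa_{ij}$$
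for scalars $\kappa_{ij}$, and $c\cdot\lambda=0$ for every $c$ used in this factor. For $l\notin\{i,j\}$, comparing coefficients of $\tilde e_l$ in $(\tilde e_i*\tilde e_j)*\tilde e_l=(\tilde e_i*\tilde e_l)*\tilde e_j$ gives $\kappa_{ij}=0$.

Each factor $s\ge1$ carries at least three different vectors $c(\ell)$, and factor $0$ carries $a$. Therefore
$$\lambda_{s,1}=\dots=\lambda_{s,4}=:\theta_s\quad(s\ge1),\qquad\sum_ia_i\lambda_{0,i}=0.\tag{4}$$

**Step 2: splitting the module.** Let $L_e$ be $*$-multiplication by $\tilde e$, for each variable $e$. These operators commute and satisfy the relations of the algebras $\Gamma_{\lambda_s}$. We claim that they can be simultaneously conjugated to block-diagonal form for $R\oplus\bigoplus M_\ell\oplus R^*$, without changing their degree-one parts.

Suppose the highest off-diagonal components $O_e$ have degree $1-j$, where $j\ge1$. Take the off-diagonal part of degree $2-j$ in each relation. The linear terms of the relations contribute nothing there. Thus the $O_e$ define a self-extension of the $R$-module $B$ of degree $-j$.

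This extension splits by Lemma 6. Conjugation by $1+h$, for a suitable $h$ of degree $-j$, therefore removes the $O_e$. Induction on $j$ proves the claim.

**Step 3: the quadratic equations.** Restrict to the block $M_\ell$ of a link $(e,e')$, with parameters $\lambda,\lambda'$. The operator $L_e-L_{e'}$ has no degree-one part, and it commutes with all the operators $L$. Its degree-zero part is therefore an $R$-endomorphism of $M_\ell$. By Lemma 3(a), this is a scalar $\gamma$.

The highest component of $L_e-L_{e'}-\gamma$ would be an endomorphism of negative degree. Hence $L_{e'}=L_e-\gamma$ on this block. From $L_e^2=\lambda L_e$ and $L_{e'}^2=\lambda'L_{e'}$ we get
$$(\lambda-2\gamma-\lambda')L_e+\gamma(\gamma+\lambda')=0 .$$
The operator $L_e$ is not scalar, so both coefficients vanish. Thus $\lambda=\pm\lambda'$. Applied to all links, this gives
$$\lambda_{0,i}=\pm\theta_1,\qquad\theta_{s+1}=\pm\theta_s.\tag{5}$$

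**Step 4: $\theta_1\ne0$.** Otherwise all $\lambda_{s,j}$ vanish, and $e\mapsto\tilde e$ defines an algebra map $g:R\to(B,*)$.

Let $\mu_l$ be the leading term of the lift. Then $g=\mathrm{id}+g_l+g_{l+1}+\cdots$, where $g_j$ has degree $-j$. This is clear if $l=1$. If $l>1$, it holds because $\alpha=0$ and hence $\tilde e=e$.

Multiplicativity of $g$ gives $\mu_l|_{R\times R}=-\delta g_l$. By Corollary 7, $\mu_l$ is a coboundary, contrary to the choice of lift.

Now (4) and (5) give $\sum\pm a_i=0$. This proves Theorem D. ∎

### 4.6. Consequences

*Proof of Theorem C.* Deciding whether positive integers $a_1,\dots,a_k$ have a vanishing signed sum is the NP-complete problem Partition [Kp]. Theorem D, Lemma 1 and formula (1) give polynomial-time reductions to all three problems. ∎

*Proof of Theorem B.* Take $a=(2,4,\dots,2^{k-1},1/y)$ and the algebra $B_a\times\mathbb C^{r-r(k)}$. Its multiplication tensor and its form $\varphi(b^d)$ are affine-linear in $y$.

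The $2^{k-1}$ sums $\pm2\pm4\pm\dots\pm2^{k-1}$ are distinct and nonzero. By Theorem D and Lemma 1, exactly $2^{k-1}$ values $y\ne0$ give points of the secant variety. Adding unused variables does not change border Waring rank, so this holds for every $n\ge r-1$.

An equation of degree less than $2^{k-1}$ must therefore vanish on the whole line, which is not contained in the variety. ∎

## 5. Proof of Theorem A

We construct a Gorenstein algebra with Hilbert function $(1,25,25,1)$ that has two separate smoothing directions. They are related by flipping one of two simplices about a common edge, as in a Whitney twist of a graph.

### 5.1. Framed algebras

Let $\dim V=25$ and $S=\operatorname{Sym}V$. We identify forms on $V$ with functionals on symmetric powers of $V$. A cubic $F$ is *concise* if $F(v\,S^2V)=0$ implies $v=0$. In that case $Z_F=S/\operatorname{Ann}F$ has Hilbert function $(1,25,25,1)$. Put
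$$I(F)=\{q\in S^2V:F(qV)=0\},\qquad K_j(F)=\big(I(F)^2S^{j-4}V\big)^\perp\subset(S^jV)^*.$$
For $\nu\in V^*$, write $\nu F=F\circ\partial_\nu$, where $\partial_\nu$ is the derivation of $S$ extending $\nu$. Up to a constant, this is the product of the two forms. We have $V^*F\subset K_4(F)$.

A *framed algebra* is a triple $(A,\varphi,\iota)$ consisting of a smoothable algebra $A$ of dimension $52$, a nondegenerate functional $\varphi$, and an algebra map $\iota:S\to A$. We require that the moments $\varphi_j=\varphi\circ\iota|_{S^jV}$ vanish for $j\le2$, and that $F=\varphi_3$ be concise.

The subspace $\Lambda=\iota(\mathbb C\oplus V)$ is then Lagrangian. The filtration by degree is $\mathbb C\subset\Lambda\subset\ker\varphi\subset A$, and its associated graded algebra is $Z_F$.

For $q\in I(F)$ we have $\iota(q)\in\Lambda^\perp=\Lambda$. Consequently $\varphi_4\in K_4(F)$, and
$$\iota(q)=\iota(v)+\text{scalar},\quad\text{where }v\in V\text{ is determined by }\varphi_4(q\,\cdot)=F(v\,\cdot).\tag{6}$$
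Translating $\iota|_V$ by $\nu\in V^*$ preserves $F$ and adds $\nu F$ to $\varphi_4$.

### 5.2. The cubic

Let $X$ have basis $e_0,\dots,e_6$. Take six *blocks* $P_b=N_b\oplus N_b^*$: the modules $P_{c(1)},P_{c(2)},P_{c(3)}$ on the index set $J=\{0,1,2,3\}$, and the same three on $J'=\{0,4,5,6\}$. Put $\mathbf N=\bigoplus N_b$ and $V=X\oplus\mathbf N$, so that $\dim V=7+18=25$.

Define $F_0$ by
$$F_0(xpq)=\langle xp,q\rangle\qquad(x\in X,\ p,q\in\mathbf N),$$
with all other components zero. The four quadrics $p_j^2$ on a block are linearly independent, so $F_0$ is concise.

Let $\delta_0,\dots,\delta_6$ be the basis of $X^*$ dual to $(e_j)$. Let $R_+$ and $R_-$ be the algebras of functions on
$$\{0,\delta_0,\dots,\delta_6\}\quad\text{and}\quad\{0,\delta_0,\delta_1,\delta_2,\delta_3,\ \delta_0-\delta_4,\ \delta_0-\delta_5,\ \delta_0-\delta_6\}.$$

Let $M_+$ be the sum of the six modules $P_c(1,1,1,1)$. Define $M_-$ in the same way on $J$. On $J'$, use instead $P_c(-1,-1,-1,-1)$, with the identity added to the action of $e_0$. Then $M_\pm$ is a symmetric $R_\pm$-module.

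By (2) and Lemma 2, the algebras $A_\pm=D(R_\pm,M_\pm)$, with the natural inclusions of $V$, are framed algebras with cubic $F_0$.

**Lemma 8.** *Modulo $V^*F_0$, every $G\in K_4(F_0)$ is supported on $S^2X\cdot S^2\mathbf N$. There it satisfies $G(q\,\cdot)=F_0(\alpha(q)\,\cdot)$ for $q\in S^2X$, where, for unique scalars $\lambda,\beta$,*
$$\alpha(e_j^2)=\lambda e_j\quad(j\le3),\qquad\alpha(e_j^2)=(\lambda-2\beta)e_j,\quad\alpha(e_0e_j)=\beta e_j\quad(j\ge4),\tag{7}$$
*and $\alpha$ kills the other monomials. Moreover, $K_5(F_0)=0$.*

*Proof.* We have
$$I(F_0)=S^2X\oplus\mathrm{Syz}\oplus I_{\mathbf N},$$
where $\mathrm{Syz}=\bigoplus\mathrm{Syz}_b$ is the space of syzygies and $I_{\mathbf N}=\ker(S^2\mathbf N\to X^*)$.

The space $I_{\mathbf N}$ contains $N_bN_{b'}$ for $b\ne b'$. Also, $S^2N_b$ maps onto the span of the four $\delta_j$ belonging to $b$. So if $b'$ has the same index set as $b$, every $q_b\in S^2N_b$ has a *partner* $q_{b'}\in S^2N_{b'}$ with $q_b-q_{b'}\in I_{\mathbf N}$.

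Let $G_i$ be the component of $G$ of degree $i$ in $\mathbf N$.

*The component $G_4$ vanishes.* We show that $I_{\mathbf N}^2=S^4\mathbf N$. Products of the spaces $N_bN_{b'}$ give all monomials in which no block occurs three or more times. Modulo these, we obtain $S^3N_b\cdot N_{b''}$ for $b''\neq b$ from $(q_b-q_{b'})N_bN_{b''}$, using a partner block $b'\notin\{b,b''\}$. We obtain $S^4N_b$ from $(q_b-q_{b'})(q'_b-q'_{b''})$, using both partner blocks.

*The component $G_3$ lies in $\mathbf N^*F_0$.* We use that $G_3$ kills $\mathrm{Syz}\cdot I_{\mathbf N}$.

A trilinear form on $X\times N_b\times N_{b'}$ that kills the syzygies of both blocks is the same as a degree-zero homomorphism $P_b\to P_{b'}$. It is therefore a multiple of $F_0$ if $b=b'$, and zero otherwise. For equal index sets this is Lemma 3(a). For different index sets, the image of $N_b$ has three vanishing coordinates and so is zero.

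Hence $G_3$ vanishes on products involving three distinct blocks. For $p,p'\in N_b$ and $p''\in N_{b''}$ with $b''\ne b$, it has the form
$$G_3(xpp'p'')=\nu_b(p'')F_0(xpp').$$

Given $b,b'\ne b''$, choose $q_b\in S^2N_b$ and $q_{b'}\in S^2N_{b'}$, both mapping to $\delta_0$. Evaluate $G_3$ on $(q_b-q_{b'})\sum e_j\otimes p^j$, where the second factor lies in $\mathrm{Syz}_{b''}$. This gives $\nu_b(p^0)=\nu_{b'}(p^0)$, and $p^0$ can be any element of $N_{b''}$. So the $\nu_b$ come from a single $\nu\in\mathbf N^*$.

After subtracting $\nu F_0$, the form $G_3$ is supported on $\bigoplus_b X\cdot S^3N_b$. Using partners, we see that it kills $\mathrm{Syz}_b\cdot S^2N_b$. So on $N_b$ it equals $\nu'(p'')F_0(xpp')$ for a functional $\nu'$. Symmetry gives $\nu'(p'')p'=\nu'(p')p''$, so $\nu'=0$.

*The component $G_2$.* It kills $S^2X\cdot I_{\mathbf N}$, so $G_2(q\,\cdot)=F_0(\alpha(q)\,\cdot)$ for a map $\alpha:S^2X\to X$. It also kills $\mathrm{Syz}^2$, so Lemma 4 applies to every block.

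Apply that lemma to the three blocks on $J$, and subtract the resulting element of $X^*F_0$. We get $\alpha(e_ie_j)\equiv\delta_{ij}\lambda e_j$ modulo $e_4,e_5,e_6$, for one scalar $\lambda$.

The blocks on $J'$ give a vector $\tau'$ and a scalar $\lambda'$. Comparing coefficients of $e_0$ gives $\tau'_j=0$ for $j\ne0$ and $\lambda=\lambda'+2\tau_0'$. This is (7), with $\beta=\tau'_0$.

*The components $G_1$ and $G_0$ vanish.* For $G_0$, use $(S^2X)^2=S^4X$. For $G_1$, it suffices to show $X\cdot\mathrm{Syz}_b=S^2X\otimes N_b$.

Variables outside the index set of $b$ cause no difficulty, as they kill $N_b$. For $i\ne j$, every $p\in N_b$ is the sum of a vector killed by $e_i$ and one killed by $e_j$. This gives $e_ie_j\otimes p$. The relation $\sum c_jz_j=0$ reduces $e_i^2\otimes p$ to such terms.

*Finally, let $H\in K_5(F_0)$.* Its first derivatives lie in $K_4(F_0)$, so they have only $\mathbf N$-degrees $2$ and $3$. This forces $H$ to have $\mathbf N$-degree $3$.

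Hence $\partial_jH=\nu_jF_0$ with $\nu_j\in\mathbf N^*$, where $\partial_j$ is the derivative along $e_j$. It follows that $\nu_j\partial_iF_0=\nu_i\partial_jF_0$. The quadrics $\partial_jF_0$ have rank at least three, so they are irreducible, and they are pairwise nonproportional. Thus all $\nu_j=0$, and $H=0$. ∎

**Lemma 9.** *For framed algebras with cubic $F_0$, the nonzero classes of $\varphi_4$ give exactly two points of $\mathbb P(K_4(F_0)/V^*F_0)$.*

*Proof.* Translate so that $\varphi_4$ has the form of Lemma 8. By (6), in $A$ we have $e_ie_j=\alpha(e_ie_j)+\kappa_{ij}$ for scalars $\kappa_{ij}$.

The identity $(e_0^2)e_1=e_0(e_0e_1)$ gives $\kappa_{00}=0$. The identity $(e_0^2)e_4=e_0(e_0e_4)$ then gives
$$\beta(\beta-\lambda)=0 .$$
The algebras $A_+$ and $A_-$ realize $(\lambda,\beta)=(1,0)$ and $(1,1)$. ∎

**Lemma 10.** *There are framed algebras whose cubics $F$ are arbitrarily close to $F_0$ and satisfy $\dim K_4(F)/V^*F\le1$.*

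*Proof.* In $A_+$, change the image of $x=\sum x_je_j$ to $x+\varepsilon(x_1e_4^*-x_4e_1^*)$. Here $e_j^*\in R_+^*$ belongs to the basis dual to $1,e_0,\dots,e_6$. The moments of degree at most two remain zero. The cubic becomes $F_\varepsilon=F_0+\varepsilon C$, where $C$ is supported on $S^3X$ and
$$C(x^3)=3(x_1x_4^2-x_4x_1^2).$$

For $q\in S^2X$, choose $q^\sharp\in S^2\mathbf N$ with $F_0(q^\sharp x)=C(qx)$ for all $x\in X$. Then $I(F_\varepsilon)$ contains $I_{\mathbf N}$, $\mathrm{Syz}$ and all $q-\varepsilon q^\sharp$.

Let $G\in K_4(F_\varepsilon)$. The arguments of Lemma 8 for $G_4$ and $G_3$ apply unchanged. So we may assume $G_4=G_3=0$, after subtracting an element of $\mathbf N^*F_\varepsilon$.

The terms $q^\sharp$ then contribute nothing to the conditions on $G_1$ and $G_2$. Hence $G_1=0$, and we may assume $G_2$ is given by (7). The remaining condition is
$$G_0(qq')=\varepsilon\,C\big(\alpha(q)q'+q\,\alpha(q')\big)\qquad(q,q'\in S^2X).$$
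Thus $(\lambda,\beta)$ determines $G$.

Apply this condition to $(e_1e_4)(e_0e_1)=(e_1^2)(e_0e_4)$. It gives $0=\varepsilon\beta\,C(e_1^2e_4)$. So $\beta=0$ when $\varepsilon\ne0$. ∎

### 5.3. The two parts meet in codimension at least two

Let $\mathcal T$ be the variety of framed algebras on $\mathbb C^{52}$ with fixed unit. To frame an algebra, one chooses $\varphi$ with $\varphi(1)=0$, then a Lagrangian containing $1$, and then $\iota|_V$, all subject to open conditions. So $\mathcal T\to\mathcal A_{52}$ is smooth, and reduced algebras are dense in $\mathcal T$.

The variety $\mathcal T$ is irreducible. Indeed, on the product algebra $\mathbb C^{52}$ the functional is a vector $(t_i)$ with $\sum t_i=0$. The discriminant $\prod t_i$ is not a square on this hyperplane, so monodromy exchanges the two families of Lagrangians.

Choose a graded subspace $W\subset S$ mapping isomorphically onto $Z_{F_0}$, and a complement $H$ of $V^*F_0$ in $(S^4V)^*$. Let $U$ be a Zariski neighbourhood of $F_0$ on which $F$ is concise, $W\to Z_F$ is an isomorphism, $H$ complements $V^*F$, and $K_5(F)=0$.

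For $F\in U$, a unique translation puts $\varphi_4$ in $H$, and then $\iota$ identifies $W$ with $A$. Thus the part of $\mathcal T$ over $U$ is the product of a smooth variety and the variety
$$\mathcal C=\{\text{framed algebras on }W:\ \iota|_W=\mathrm{id},\ F\in U,\ \varphi_4\in H\}.$$

The variety $\mathcal C$ is irreducible. It is closed in $U\times\operatorname{Hom}(S^2W,W)$, because $F$ determines $\varphi$ on $W$, and nondegeneracy follows from that of $Z_F$.

Each product in $\mathcal C$ is a lift of $Z_F$. Rescaling $\iota|_V$ by $\theta$ and $\varphi$ by $\theta^{-3}$ fixes $F$ and multiplies the term $\mu_j$ by $\theta^j$. So $\mathcal C$ is a weighted cone over $U$. Its set of vertices $L\subset U$ is its image in $U$. Hence $L$ is closed and irreducible, and it is a proper subvariety of $\mathcal C$.

We claim that $\varphi_4$ vanishes only on $L$. If $\varphi_4=0$, then (6) shows that $\iota(q)$ is a scalar for every $q\in I(F)$. Hence $\varphi_5\in K_5(F)=0$. The identity $\varphi_5(q\,\cdot)=\iota(q)F$ then gives $\iota(q)=0$. Since $I(F)S^3V=S^5V$, all higher moments vanish too. So $\ker\iota=\operatorname{Ann}F$, which proves the claim.

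The map $\mathcal P=(\mathcal C\setminus L)/\mathbb C^*\to U$ is proper, and $[\varphi_4]$ defines a morphism $\mathcal P\to\mathbb P(H)$. By Lemma 9, the fibre over $F_0$ maps onto exactly two points. Choose disjoint Euclidean neighbourhoods of them. By properness, over a small ball around $F_0$ the space $\mathcal P$ is the disjoint union of their preimages $\mathcal P_+$ and $\mathcal P_-$.

Let $\mathcal C_\pm$ be the closures of the cones over $\mathcal P_\pm$. They are closed analytic subsets covering $\mathcal C$ near the vertex $F_0$. Neither germ contains the other, since each contains a punctured orbit tending to $F_0$ that misses the other.

A point of $\mathcal C_+\cap\mathcal C_-$ is a vertex $F$ over which two different values of $[\varphi_4]$ occur. Therefore
$$\mathcal C_+\cap\mathcal C_-\subset\{F\in L:\dim K_4(F)/V^*F\ge2\}.$$
By Lemma 10, the right side is a proper closed subset of $L$. It has codimension at least two in $\mathcal C$.

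Hartshorne's connectedness theorem [Ha] says that the spectrum of a Noetherian local ring satisfying $S_2$ cannot be disconnected by removing a closed subset of codimension at least two. So the analytic local ring of $\mathcal C$ at $F_0$ fails $S_2$, and hence so does the algebraic one. It follows that **$\mathcal A_{52}$ fails $S_2$ at the Gorenstein algebra $Z_{F_0}$.**

### 5.4. Conclusion

For $r\ge52$, put $A=Z_{F_0}\times\mathbb C^{r-52}$. By §2, $\mathcal A_r$ fails $S_2$ at $A$. The scheme $\operatorname{Spec}A$ embeds in every smooth variety of dimension at least $25$. This gives part 4 of Theorem A.

Lemma 1 gives part 3, and part 1 for $n=r-1$. For larger $n$, consider the open subset of $\Sigma(r,d,n)$ of forms that need exactly $r$ variables. It is a locally trivial bundle over a Grassmannian, with fibre the corresponding open subset of $\Sigma(r,d,r-1)$. This completes part 1.

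For part 2, we use the Embedding Theorem of [CLPS]. Let $\kappa_{r-1}$ be the union of the spans of the length-$(r-1)$ subschemes of $Y$. For a $(2r-1)$-very ample embedding, that theorem says that the projective bundle of spans over the smoothable component of $\operatorname{Hilb}_r(Y)$ maps isomorphically to $\sigma_r(Y)$ outside $\kappa_{r-1}$.

A nondegenerate functional on $A$ gives a point in the span of $\operatorname{Spec}A$ that lies in the span of no proper subscheme. This point is not in $\kappa_{r-1}$, because the union of $\operatorname{Spec}A$ with any scheme of length $r-1$ is linearly independent. So $\sigma_r(Y)$ at this point is smoothly equivalent to $\mathcal A_r$ at $A$, and it fails $S_2$. ∎

**Remaining cases.** Theorem A does not decide normality or Cohen–Macaulayness for sufficiently positive embeddings in dimensions $3$ through $24$, or for $4\le r\le51$.
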